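\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\textnormal{(\theenumi)}}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tS}{\widetilde{S}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
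\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Unimodular Groups and Measure Equivalence]{Unimodular Groups That Are
Not Measure Equivalent to Any Countable Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a unimodular second countable locally compact group need not be
measure equivalent to any countable group. The examples include
$\SL_n(\Q_p)\ltimes\Q_p^n$ for $n\ge3$, connected reductive Lie groups, and
compactly generated totally disconnected groups that are simple.
\end{abstract}

\subjclass[2020]{37A20, 22D40, 22E40}
\keywords{Measure equivalence, locally compact groups, cocycles, central
extensions, lattices}
\maketitle

\section{Introduction}

By a theorem of Borel \cite{Bor}, every connected semisimple Lie group contains
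a lattice, and is therefore measure equivalent to a countable group. Many
unimodular groups have no lattice, and one can ask whether the weaker
conclusion still holds for them. Is every unimodular second countable locally
compact group measure equivalent to a countable group? Our purpose is to show
that the answer is no.

To see what is involved, suppose that $\Gamma$ is a countable group acting on a
probability space $(X,\mu)$ and preserving the measure. A Borel cocycle
$c:\Gamma\times X\to G$ with values in a unimodular group gives an action of
$\Gamma$ on $X\times G$:
\begin{equation}\label{eq:skew}
  \gamma\cdot(x,g)=\bigl(\gamma x,\,c(\gamma,x)g\bigr).
\end{equation}
The groups $\Gamma$ and $G$ are \emph{measure equivalent} if $X$ and $c$ can be
chosen so that \eqref{eq:skew} has a fundamental domain of finite measure.
When $X$ is a point, this says that $\Gamma$ is a lattice in $G$. A general $X$
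allows much more. For instance, every noncompact amenable unimodular group is
measure equivalent to $\Z$ (see \cite{KKR}). This covers the most familiar
unimodular groups without lattices, such as $\Q_p$ and the simply connected
nilpotent Lie groups with no rational form.

Our main result (Theorem~\ref{thm-main}) gives three kinds of unimodular groups
that are not measure equivalent to any countable group. The first is the
special affine group $\SL_n(\Q_p)\ltimes\Q_p^n$ with $n\ge3$. The second comes
from a family $G_\theta$ of connected Lie groups with Lie algebra
$\mathfrak{sp}_4(\R)\oplus\mathfrak{sp}_4(\R)\oplus\R$. We show that $G_\theta$
is measure equivalent to a countable group exactly when the parameter $\theta$
is rational. The third is a compactly generated, totally disconnected, simple
group. We know of no earlier example of any kind.

Two earlier results are close to ours. Bader, Caprace, Gelander and Mozes
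\cite{BCGM} found the first compactly generated simple locally compact groups
without lattices. In terms of \eqref{eq:skew}, they exclude the one-point space,
whereas for our simple group we exclude every $X$. Furman \cite{Fur2} found the
first ergodic probability measure preserving equivalence relations that are not
generated by a free action of any countable group. His examples come from
particular actions of groups that do have lattices. For our groups the cross
section relation of \emph{every} free ergodic probability measure preserving
action has this property (Corollary~\ref{cor-cross}).

Our main tool is Furman's method of composing a coupling with its inverse
\cite{Fur1}, which was developed further in \cite{MS,Kid,BFS,GH}. Its input is
a rigidity theorem for cocycles from $G$ to itself, and Zimmer's superrigidity
theorem \cite{Zim} supplies one modulo the radical. The radical causes two
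difficulties. First, the theorem of Fisher and Margulis \cite{FM}, which allows
targets that are not reductive, has an integrability hypothesis that is not
available here. We use relative property~(T) instead (Lemma~\ref{lem-affine}).
Second, the method depends on a uniqueness statement that fails when $G$ has a
center. We first apply it modulo the center, and then remove the remaining
central twist with a continuous family of rank-one projections
(Lemma~\ref{lem-rank-one}). The simple example combines the affine one with a
construction of Smith \cite{Smi}.

\section{Preliminaries}

We refer to \cite{Zim} for cocycles and algebraic hulls, to \cite{BHV} for
property~(T), and to \cite{BFS,KKR} for measure equivalence of locally compact
groups. All locally compact groups are second countable, all measure spaces are
standard, and ``p.m.p.''\ means probability measure preserving. An identity
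involving group elements and points of a measure space is meant to hold almost
everywhere for each choice of the group elements.

Let $\alpha:H\times Z\to L$ be a Borel cocycle, so that
$\alpha(gh,z)=\alpha(g,hz)\alpha(h,z)$. The cocycles \emph{cohomologous} to
$\alpha$ are those of the form
\[
  \alpha^\psi(h,z):=\psi(hz)\alpha(h,z)\psi(z)^{-1}
\]
with $\psi:Z\to L$ measurable. We view homomorphisms as cocycles that do not
depend on $z$. We call $\alpha$ \emph{compact} if it is cohomologous to a cocycle
with values in a compact subgroup. If $L$ acts on a standard Borel space $W$, a
measurable map $\phi:Z\to W$ is \emph{$\alpha$-equivariant} if
$\phi(hz)=\alpha(h,z)\phi(z)$.

\subsection{Couplings}\label{sec:couplings}

Let $G$ be unimodular. A \emph{coupling} of a countable group $\Gamma$ with $G$
is a pair $(X,c)$ for which the action \eqref{eq:skew} on $\Omega=X\times G$ has
a fundamental domain $D$ of finite measure. We can assume that the cocycle
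identity holds everywhere and that $D$ is an exact Borel fundamental domain
\cite{KKR}. Passing to an ergodic component, we also assume that $\Gamma$ is
ergodic on $X$. Measure equivalence extends to an equivalence relation on
unimodular groups, under which a group is equivalent to its quotient by any
compact normal subgroup \cite{BFS,KKR}.

A \emph{self-coupling} of $G$ is a $\sigma$-finite measure space $\Sigma$ with
commuting left and right Borel actions of $G$, each of which is isomorphic to
the translation action on the product of $G$ with a finite measure space. Using
the right action, we write $\Sigma=Z\times G$, with $Z$ normalized to have
measure one. Then
\[
  g\cdot(z,h)\cdot h'=\bigl(gz,\,\alpha(g,z)hh'\bigr)
\]
for a p.m.p.\ action on $Z$ and a cocycle $\alpha:G\times Z\to G$, which we call
the cocycle of $\Sigma$. Let $\pi:G\to L$ be a continuous homomorphism into a
Polish group. The formula $\Psi(z,h)=\psi(z)\pi(h)$ matches the maps $\psi$ such
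that $(\pi\circ\alpha)^\psi=\pi$ with the maps $\Psi:\Sigma\to L$ such that
\begin{equation}\label{eq:biequiv}
  \Psi(g\sigma h)=\pi(g)\Psi(\sigma)\pi(h).
\end{equation}

Each coupling $(X,c)$ has a \emph{double}. This is the self-coupling
$\Sigma=\Gamma\backslash(\Omega\times\Omega)$ with actions
$g[\omega,\omega']h=[\omega g^{-1},\omega'h]$. A solution of \eqref{eq:biequiv}
on the double has the form $\Psi[x,g,y,h]=\pi(g)^{-1}F(x,y)\pi(h)$, where
\begin{equation}\label{eq:F}
  F(\gamma x,\gamma y)=\pi(c(\gamma,x))\,F(x,y)\,\pi(c(\gamma,y))^{-1}.
\end{equation}

We say that $\alpha:G\times Z\to G$ \emph{escapes along} a subgroup $H$ if there
are $h_j\in H$ with $\alpha(h_j,z)\to\infty$ for almost all $z$. This property
passes to invariant sets of positive measure and to almost every ergodic
component. It prevents $\alpha|_H$ from being compact, since for a compact cocycle
there is a compact set containing $\alpha(h,z)$ with probability at least $1/2$
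for every $h$.

\begin{lemma}\label{lem-escape}
The cocycle of a self-coupling escapes along every subgroup that is not
relatively compact.
\end{lemma}

\begin{proof}
The left representation on $L^2(\Sigma)$ is a multiple of the regular
representation, so its coefficients vanish at infinity. If $K\subset G$ is compact
and $W$ is a compact neighborhood of $e$, then
\[
  \langle g\cdot1_{Z\times W},1_{Z\times KW}\rangle
  \ge \operatorname{Haar}(W)\cdot\operatorname{Prob}\{z:\alpha(g,z)\in K\}.
\]
Thus $\alpha(g,\cdot)\to\infty$ in measure as $g\to\infty$. Take any sequence in
the subgroup that tends to infinity, and pass to a subsequence.
\end{proof}

\subsection{Cocycles}

The double of an ergodic coupling need not be ergodic. The following standard
fact lets us work one component at a time (compare \cite{FMW}).

\begin{lemma}\label{lem-components}
Let $\alpha:H\times Z\to L$ be a cocycle over a p.m.p.\ action, and let $W$ be a
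standard Borel $L$-space. The ergodic components that admit an
$\alpha$-equivariant map to $W$ form a measurable set, and their union admits
such a map.
\end{lemma}

\begin{proof}
An ergodic component is either nonatomic or a finite set with uniform measure.
By Rokhlin's theorem, after a countable partition of the space $E$ of components,
we can write $Z=E\times Z'$ for a fixed probability space $Z'$. The pairs
$(e,\phi)\in E\times L^0(Z',W)$ such that $\phi$ is equivariant over $e$ form a
Borel set. Now apply the Jankov--von Neumann selection theorem.
\end{proof}

The lemma applies to the equation $\alpha^\psi=\pi$, which says that $\psi$ is
equivariant for the cocycle $(\pi,\alpha)$ and the action of $L\times L$ on $L$.

From now on $k$ denotes $\R$ or $\Q_p$. The next lemma is a well known form of
the Borel density theorem.

\begin{lemma}\label{lem-unipotent}
Let $H\subset\GL_m(k)$ be generated by unipotent one-parameter subgroups. A
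probability measure on $M_m(k)$ that is invariant under conjugation by $H$ is
carried by the commutant of $H$.
\end{lemma}

\begin{proof}
Let $u(t)$ be one of the subgroups. If $x$ does not commute with it, then
$u(t)xu(t)^{-1}$ is a nonconstant polynomial in $t$, and tends to infinity with
$t$. By invariance, such $x$ form a null set. The commutant of $H$ is the
intersection of the commutants of finitely many of these subgroups.
\end{proof}

We will use three published results about cocycles.

\begin{thm}\label{thm-known}
Let $\alpha:H\times Z\to L$ be a cocycle over an ergodic p.m.p.\ action, where $H$
and $L$ are locally compact.
\begin{enumerate}
\item \textnormal{\cite[Theorem~9.1.1]{Zim}} If $H$ has property
\textnormal{(T)} and $L$ is amenable, then $\alpha$ is compact.
\item \textnormal{\cite{MoS}} If $L$ is abelian and $\chi\circ\alpha$ is a
coboundary for every character $\chi$ of $L$, then $\alpha$ is a coboundary.
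\item \textnormal{\cite[Theorems~5.2.5 and~10.1.6]{Zim}} Let $H=\bH(k)$, where
$\bH$ is simply connected, absolutely almost simple and of $k$-rank at least two.
Let $L=\bM(k)$, where $\bM$ is connected, adjoint and $k$-simple. If the algebraic
hull of $\alpha$ is $\bM$, then either $\alpha$ is compact, or it is cohomologous
to the restriction of a surjective $k$-homomorphism $\bH\to\bM$.
\end{enumerate}
\end{thm}

By ergodicity, the conclusion of (a) holds for an arbitrary $L$ provided there is
an $\alpha$-equivariant map into an $L$-space with finitely many orbits and
amenable stabilizers. We will use (a) in this form as well.

The groups $\SL_n(k)$ and $\SL_n(k)\ltimes k^n$ have property~(T) for $n\ge3$, and
so does the universal cover of $\Symp_4(\R)$. The pair
$(\SL_m(k)\ltimes k^m,k^m)$ has relative property~(T) for $m\ge2$ \cite{BHV}. To
produce almost invariant vectors we use Raikov's theorem: a sequence of continuous
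positive definite functions that tends to $1$ pointwise does so uniformly on
compact sets. Finally, in an ergodic p.m.p.\ action of $\SL_n(k)$, every closed
noncompact subgroup is ergodic \cite{HM}.

The form of superrigidity that we need is the following. Some care is required
because of the infinite center in the second case, and we give the proof in
\S\ref{sec:proof-dichotomy}.

\begin{prop}\label{prop-dichotomy}
Let $H=\SL_n(k)$ and $\bM=\PGL_n$ with $n\ge3$, or let $k=\R$, let $H$ be the
universal cover of $\Symp_4(\R)$ and let $\bM=\PGSp_4$. A cocycle
$\beta:H\times Z\to\bM(k)$ over an ergodic p.m.p.\ action is either compact, or
cohomologous to the natural map $H\to\bM(k)$ followed by a $k$-automorphism
of~$\bM$.
\end{prop}

\subsection{Three Groups}

\begin{example}[The Affine Group]\label{ex-affine}
Fix a prime $p$ and $n\ge3$, and let $V=\Q_p^n$. Put
\[
  A:=\SL_n(\Q_p)\ltimes V\quad\text{and}\quad\Aff(V):=\GL_n(\Q_p)\ltimes V .
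\]
Let $\Aff^1(V)$ consist of the affine maps whose linear part has determinant of
absolute value one. Both $A$ and $\Aff^1(V)$ are unimodular, and $A$ is a closed
cocompact normal subgroup of $\Aff^1(V)$.
\end{example}

\begin{example}[Central Extensions]\label{ex-central}
Let $S_0=\Symp_4(\R)/\{\pm1\}$, and let $\tS_0$ be its universal cover. The center
$\Pi$ of $\tS_0$ is isomorphic to $\Z\times\Z/2$. Fix a surjection
$\kappa:\Pi\to\Z$, and for $\theta\in\R$ put
\[
  G_\theta:=(\tS_0\times\tS_0\times\R)\big/
  \{\,(z_1,z_2,-\kappa(z_1)-\theta\kappa(z_2)):z_1,z_2\in\Pi\,\}.
\]
This connected unimodular Lie group is a central extension
\[
  1\longrightarrow\R\longrightarrow G_\theta
  \overset{q}{\longrightarrow}S\longrightarrow1
\]
of $S:=S_0\times S_0$. The image of $\tS:=\tS_0\times\tS_0$ in $G_\theta$ meets
$\R$ in $\Z+\theta\Z$. Its closure is a cocompact normal subgroup, so $G_\theta$
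has property~(T). Note that $\Aut S_0=\PGSp_4(\R)$, and that $S$ has finite index
in $\Aut S=(\Aut S_0)^2\rtimes\Z/2$.
\end{example}

\begin{example}[A Simple Group]\label{ex-simple}
Let $M\subset\Sym(I)$ and $N\subset\Sym(J)$ be nontrivial closed transitive
permutation groups on countable sets. Suppose that both are compactly generated,
have compact point stabilizers, and are generated by their point stabilizers.
Smith \cite{Smi} constructs a closed group $\cU(M,N)$ of automorphisms of the
$(|I|,|J|)$-biregular tree. It preserves the bipartition, and its vertex
stabilizers induce $M$ and $N$ on the neighbors of vertices of the two types. He
proves that $\cU(M,N)$ is locally compact, compactly generated and simple. The
edge stabilizers have finite orbits, and so are compact.

We take $N=\Sym(3)$, and we let $M$ be the group $A$ acting on the cosets of
$\SL_n(\Z_p)\ltimes\Z_p^n$. This action is faithful because $A$ has no nontrivial
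compact normal subgroup, and the conjugates of $\SL_n(\Z_p)\ltimes\Z_p^n$ generate
$A$. Let $\cU:=\cU(A,\Sym(3))$. It is totally disconnected, and it is unimodular
because it is simple and nonabelian. A vertex stabilizer is either compact or an
extension of $A$ by a compact normal subgroup.
\end{example}

\section{Building the Homomorphism}

In the next section we show that a coupling of a countable group with $A$ or
$G_\theta$ yields a lattice in $\Aff^1(V)$ or $G_\theta$. Here we set up the
construction, which has three parts. Rigidity of self-couplings gives a solution
$F$ of \eqref{eq:F}. Next, we arrange that $F(x,y)=f(x)^{-1}f(y)$, so that $f$
turns $c$ into a homomorphism. For $G_\theta$ this is done first modulo the center
and then in the center. Finally, the fundamental domain forces the image of the
homomorphism to be a lattice.

\subsection{Taut Homomorphisms}

Adapting the terminology of \cite{BFS}, we call a continuous homomorphism
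$\pi:G\to L$ into a Polish group \emph{taut} if
\begin{enumerate}
\item the point mass at $e$ is the only probability measure on $L$ that is
invariant under conjugation by $\pi(G)$, and
\item $\pi\circ\alpha$ is cohomologous to $\pi$ whenever $\alpha$ is the cocycle of
a self-coupling of $G$.
\end{enumerate}

\begin{prop}\label{prop-affine}
The inclusion $A\to\Aff(V)$ is taut.
\end{prop}

\begin{prop}\label{prop-central}
The homomorphism $q:G_\theta\to\Aut S$ is taut.
\end{prop}

The proofs take some space, so we postpone them to \S\ref{sec:proof-affine} and
\S\ref{sec:proof-central}. The next result is Furman's argument \cite{Fur1}, in
essentially the form given in \cite{BFS}. We include its short proof.

\begin{prop}\label{prop-glue}
If $\pi:G\to L$ is taut and $(X,c)$ is a coupling of $\Gamma$ with $G$, then
$\pi\circ c$ is cohomologous to a homomorphism $\rho:\Gamma\to L$.
\end{prop}

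\begin{proof}
Condition (b), applied to the double, gives $F$ satisfying \eqref{eq:F}. Put
\[
  B(x,g,y,w):=\pi(g)^{-1}F(x,y)F(y,w)F(x,w)^{-1}\pi(g).
\]
By \eqref{eq:F}, this is a function on $\Gamma\backslash(\Omega\times X\times X)$.
That space has finite $G$-invariant measure, and $B$ is equivariant for conjugation
by $\pi(G)$. Hence $B=e$ by condition (a). By Fubini's theorem there is $w$ such
that $f(x):=F(x,w)^{-1}$ satisfies $F(x,y)=f(x)^{-1}f(y)$. Now \eqref{eq:F} reads
\[
  (\pi\circ c)^f(\gamma,x)=(\pi\circ c)^f(\gamma,y).
\]
Thus $(\pi\circ c)^f$ does not depend on the point, and is a homomorphism.
\end{proof}

\begin{lemma}\label{lem-lattice}
Let $G$ be a closed cocompact normal subgroup of a unimodular group $L$, and let
$(X,c)$ be a coupling of $\Gamma$ with $G$. If $c$ is cohomologous in $L$ to a
homomorphism $\rho$, then $\rho$ has finite kernel and $\rho(\Gamma)$ is a lattice
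in $L$.
\end{lemma}

\begin{proof}
A Borel section identifies $L$, as a measured left $G$-space, with the product of
$G$ and a finite measure space. So the action defined by $c$ on $X\times L$ has a
fundamental domain of finite measure. Therefore the isomorphic action
$\gamma(x,l)=(\gamma x,\rho(\gamma)l)$ has one too, say $D'$.

The representation of $\Gamma$ on $L^2(X\times L)$ is then a multiple of the regular
representation. Considering the vectors $1_{X\times K}$, we see that
$\operatorname{Haar}(\rho(\gamma)K\cap K)\to0$ as $\gamma\to\infty$ for every
compact $K$. Hence $\rho$ is proper. The function
$u(l)=\mu\{x:(x,l)\in D'\}$ is integrable and satisfies
$\sum_\gamma u(\rho(\gamma)l)=1$. So $\rho(\Gamma)$ has finite covolume.
\end{proof}

\subsection{Removing the Central Twist}

The next lemma replaces condition (a) in the central direction. For a single
transformation it is related to the results on tightness in \cite{AW}. The use of
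an invariant Hilbert--Schmidt operator is familiar from the weakly mixing case in
\cite{Pop}. We cannot assume weak mixing, and use a perturbation argument instead.

\begin{lemma}\label{lem-rank-one}
Let $\Gamma\curvearrowright(X,\mu)$ be an ergodic p.m.p.\ action. Suppose that
$a:\Gamma\times X\to\R$ and $F:X\times X\to\R$ are measurable and that
\begin{equation}\label{eq:aF}
  a(\gamma,x)-a(\gamma,y)=F(\gamma x,\gamma y)-F(x,y).
\end{equation}
Then there is a measurable $h:X\to\R$ such that $a(\gamma,x)+h(x)-h(\gamma x)$ is
essentially constant for each $\gamma$.
\end{lemma}

\begin{proof}
For $t\in\R$, define unitaries on $L^2(X)$ by
$(U^t_\gamma\xi)(\gamma x)=e^{ita(\gamma,x)}\xi(x)$. By \eqref{eq:aF}, they commute
with the integral operator $K_t$ whose kernel is $e^{itF(x,y)}$. The map
$t\mapsto K_t$ is continuous in the Hilbert--Schmidt norm, and $K_0$ is the
projection onto the constants. So for small $t$, the spectral projection $P_t$ of
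$K_t^*K_t$ for $(1/2,\infty)$ has rank one and is norm continuous in $t$. Put
\[
  \xi_t:=\|P_t1\|^{-1}P_t1 .
\]
Then $t\mapsto\xi_t$ is continuous, $\xi_0=1$, and $\xi_t$ is an eigenvector of each
$U^t_\gamma$. In particular $|\xi_t|$ is invariant, so $|\xi_t|=1$.

It follows that $\xi_s\xi_t\overline{\xi_{s+t}}$ is an eigenfunction for the action
of $\Gamma$ on $X$. For small $s$ and $t$ its integral is nonzero. It is then
invariant, and hence constant. Therefore
\[
  W_t(x,y):=\xi_t(x)\overline{\xi_t(y)}
\]
satisfies $W_{s+t}=W_sW_t$ for small $s$ and $t$. This local homomorphism extends to
a strongly continuous one-parameter unitary group in $L^\infty(X\times X)$. By
Stone's theorem, $W_t=e^{itR}$ for a real measurable function $R$.

For small $t$ we have $W_t(x,y)W_t(y,w)=W_t(x,w)$. Letting $t$ run through a sequence
tending to zero gives $R(x,y)+R(y,w)=R(x,w)$. Thus $R(x,y)=h(x)-h(y)$ for some $h$.
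The eigenvector equation gives
\[
  W_t(\gamma x,\gamma y)=e^{it(a(\gamma,x)-a(\gamma,y))}W_t(x,y)
\]
for small $t$. In the same way we obtain
$a(\gamma,x)+h(x)-h(\gamma x)=a(\gamma,y)+h(y)-h(\gamma y)$.
\end{proof}

\begin{prop}\label{prop-virtual}
If a countable group $\Gamma$ is measure equivalent to $G_\theta$, then a subgroup of
finite index in $\Gamma$ maps with finite kernel onto a lattice in $G_\theta$.
\end{prop}

\begin{proof}
Let $(X,c)$ be a coupling. By Propositions \ref{prop-central} and~\ref{prop-glue},
there are $f:X\to\Aut S$ and a homomorphism $\bar\rho$ with $(q\circ c)^f=\bar\rho$.
Multiplying $f$ on the left by a constant, we can assume that $X_0=f^{-1}(S)$ has
positive measure. The subgroup $\Gamma_0=\bar\rho^{-1}(S)$ has finite index and
preserves $X_0$, while every other element of $\Gamma$ moves $X_0$ off itself. So
$(X_0,c)$ is an ergodic coupling of $\Gamma_0$ with $G_\theta$. We replace $\Gamma$
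and $X$ by $\Gamma_0$ and $X_0$. After lifting $f$ to $G_\theta$ and changing $c$
accordingly, we have
\[
  c(\gamma,x)=s(\gamma)\,a(\gamma,x),
\]
where $s(\gamma)\in G_\theta$ lifts $\bar\rho(\gamma)$ and $a(\gamma,x)$ lies in the
central subgroup $\R$.

Let $\Sigma=Z\times G_\theta$ be the double of this coupling, with cocycle $\alpha$.
The map $\bar\Psi[x,g,y,h]=q(g^{-1}h)$ is well defined and solves
\eqref{eq:biequiv} for $q$. Lift the corresponding map $Z\to S$ to a map
$\psi:Z\to G_\theta$. Then $\alpha^\psi(g,z)=g\,b(g,z)$ for a cocycle $b$ with values
in $\R$. Since $G_\theta$ has property~(T), $b$ is a coboundary by
Theorem~\ref{thm-known}(a) and Lemma~\ref{lem-components}. So we can choose the lift
with $b=0$.

Thus $\bar\Psi$ lifts to a solution of \eqref{eq:biequiv} for the identity map of
$G_\theta$. The associated function $F$ takes values in $\ker q=\R$, and \eqref{eq:F}
becomes \eqref{eq:aF}. By Lemma~\ref{lem-rank-one}, $c$ is cohomologous to a
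homomorphism. Now apply Lemma~\ref{lem-lattice} with $L=G_\theta$.
\end{proof}

\section{The Main Theorem}

\begin{thm}\label{thm-main}
Let $A$, $G_\theta$ and $\cU$ be the unimodular groups of
Examples~\textnormal{\ref{ex-affine}--\ref{ex-simple}}.
\begin{enumerate}
\item For every prime $p$ and every $n\ge3$, the group $A=\SL_n(\Q_p)\ltimes\Q_p^n$
is not measure equivalent to any countable group.
\item The connected Lie group $G_\theta$ is measure equivalent to a countable group if
and only if $\theta$ is rational.
\item The compactly generated simple group $\cU$ is not measure equivalent to any
countable group.
\end{enumerate}
\end{thm}

We prove (a) and (b) here. Part (c) is deduced from (a) in \S\ref{sec:simple}.

\begin{proof}[Proof of \textnormal{(a)}]
Suppose that $(X,c)$ is a coupling of $\Gamma$ with $A$. By Propositions
\ref{prop-affine} and~\ref{prop-glue}, $c^f$ is a homomorphism $\rho$ for some
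$f:X\to\Aff(V)$. Let $\delta$ be the absolute value of the determinant of the linear
part. Then
\[
  \delta(f(\gamma x))=\delta(\rho(\gamma))\,\delta(f(x)).
\]
A probability measure on $(0,\infty)$ is not invariant under any nontrivial dilation.
So $\delta\circ\rho=1$, and $\delta\circ f$ is constant by ergodicity. After
multiplying $f$ on the left by a constant, we can assume that it takes values in
$\Aff^1(V)$. By Lemma~\ref{lem-lattice}, $\Aff^1(V)$ has a lattice.

A familiar volume argument shows that this is impossible. The compact open subgroups
\[
  K_m:=\bigl(1+p^2M_n(\Z_p)\bigr)\ltimes p^{-m}\Z_p^n
\]
are torsion free. A discrete subgroup therefore meets each $K_m$ trivially, and its
covolume is at least the Haar measure of $K_m$. These measures tend to infinity.
\end{proof}

\begin{proof}[Proof of \textnormal{(b)}]
If $\theta$ is rational, then $\Z+\theta\Z$ is a lattice in $\R$. In that case the
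inverse image in $\tS$ of a lattice in $S$ maps onto a lattice in $G_\theta$.

For the converse, Proposition~\ref{prop-virtual} allows us to assume that $G_\theta$
contains a lattice $\Lambda$. Let $Q$ be the closure of $q(\Lambda)$. The commutator
map of $G_\theta$ factors through a continuous map $S\times S\to G_\theta$. Since
$\Lambda$ is discrete, two of its elements commute if their images in $S$ are close
enough to $e$. Hence the identity component of $Q$ is abelian. As $S/Q$ has finite
invariant measure, the Lie algebra of $Q$ is an ideal by the Borel density theorem
\cite[Theorem~3.2.5]{Zim}. So $Q$ is discrete.

It follows that $q(\Lambda)$ is a lattice in $S$ and that $\Lambda\R$ is closed. Then
$\Lambda$ is a lattice in $\Lambda\R$ \cite[Lemma~1.6]{Rag}. It is also normal there,
so $\Lambda\R/\Lambda\cong\R/(\Lambda\cap\R)$ is a circle group.

Let $\widetilde\Lambda$ be the inverse image of $q(\Lambda)$ in $\tS$. It is a lattice
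in a group with property~(T), so its abelianization is finite. Consequently the
homomorphism
\[
  \widetilde\Lambda\longrightarrow\Lambda\R\longrightarrow\R/(\Lambda\cap\R)
\]
has finite image. That image contains the image of $\Z+\theta\Z$. Thus $\Z+\theta\Z$
is discrete, and $\theta$ is rational.
\end{proof}

Two unimodular groups are measure equivalent if they have essentially free ergodic
p.m.p.\ actions whose cross section equivalence relations are stably orbit equivalent
\cite{KKR}. So the theorem has the following consequence.

\begin{cor}\label{cor-cross}
Let $G$ be $A$, $\cU$, or $G_\theta$ with $\theta$ irrational. No cross section
equivalence relation of an essentially free ergodic p.m.p.\ action of $G$ is stably
orbit equivalent to the orbit relation of an essentially free p.m.p.\ action of a
countable group.
\end{cor}

\begin{remark}
The obstruction in (b) is invisible to quasi-isometry. Let $R\subset S$ be the simply
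connected solvable factor in an Iwasawa decomposition. Then $R\times\R$ is a closed
cocompact subgroup of both $G_\theta$ and $S\times\R$. Hence every $G_\theta$ is
quasi-isometric to $\Lambda\times\Z$, where $\Lambda$ is a cocompact lattice in~$S$.
\end{remark}

\section{Passing to a Simple Group}\label{sec:simple}

Part (c) of Theorem~\ref{thm-main} follows from the next result. It is in the spirit
of the rigidity theorems for free products in \cite{AG}. Furman's method has been
used before with the automorphism group of a countable structure as its target; see
\cite{Kid,GH}.

\begin{prop}\label{prop-tree}
Let a unimodular group $G$ act continuously and without inversions on a countable
tree $T$. Suppose that the edge stabilizers are compact and that the vertex
stabilizers have property~\textnormal{(T)}. If a countable group $\Gamma$ is measure
equivalent to $G$, then each noncompact vertex stabilizer $G_v$ is measure equivalent
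to a subgroup of $\Gamma$.
\end{prop}

Indeed, $\cU$ satisfies the hypotheses, and its noncompact vertex stabilizers are
measure equivalent to $A$. So a countable group measure equivalent to $\cU$ would
contradict part~(a).

\begin{proof}
Let $\cV$ be the set of vertices with noncompact stabilizer. We first show that
$G\to\Sym(\cV)$ is taut. The stabilizer of two distinct vertices is compact. Hence for
$v\in\cV$, all orbits of $G_v$ on $\cV\setminus\{v\}$ are infinite, and the point mass
at $v$ is the only $G_v$-invariant probability measure on $\cV$. It follows that
\begin{equation}\label{eq:selfmaps}
  \parbox{0.82\textwidth}{a conjugation invariant probability measure on the set of
  all maps $\cV\to\cV$ is the point mass at the identity.}
\end{equation}
This gives condition (a).

Now let $\Sigma=Z\times G$ be a self-coupling with cocycle $\alpha$, and fix
$v\in\cV$. We claim that there is an $\alpha|_{G_v}$-equivariant map $\phi_v$ from $Z$
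to the vertices of $T$. This is due to Adams and Spatzier \cite{AS}, and here is a
short argument.

For $t>0$ the kernel $e^{-td(w,w')}$ on the vertices is positive definite. So it equals
$\langle\xi_w,\xi_{w'}\rangle$ for a total equivariant family of unit vectors in a
representation $\cH_t$ of $G$. Let $G_v$ act on $L^2(Z,\cH_t)$ through $\alpha$, and fix
a vertex $o$. As $t\to0$, the constant function $\xi_o$ becomes almost invariant. By
property~(T), there are invariant vectors $\eta$ that vanish only on sets of arbitrarily
small measure. Where $\eta(z)\ne0$, the function
$w\mapsto|\langle\eta(z),\xi_w\rangle|$ is not identically zero, and it tends to zero as
$d(o,w)\to\infty$. The set on which it exceeds half its supremum is nonempty and bounded.
Take the center of that set. If the center is the midpoint of an edge, take the initial
vertex for a fixed invariant orientation. Patching the resulting maps over invariant sets
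proves the claim.

By Lemma~\ref{lem-escape}, no $G_v$-invariant set of positive measure has an equivariant
map to a countable $G$-set with compact stabilizers. Apply this to the vertices outside
$\cV$, and then to pairs of distinct vertices. We find that $\phi_v$ takes values in $\cV$
and is unique. Uniqueness gives $\phi_{gv}(gz)=\alpha(g,z)\phi_v(z)$ for all $g\in G$. Thus
$\Psi_1(z,h)(v):=h^{-1}\phi_v(z)$ defines a self-map of $\cV$ with
\[
  \Psi_1(g\sigma h)=h^{-1}\Psi_1(\sigma)g^{-1}.
\]
Exchanging the two actions, we obtain $\Psi_2$ with $\Psi_2(g\sigma h)=g\Psi_2(\sigma)h$.
The products $\Psi_2\Psi_1$ and $\Psi_1\Psi_2$ descend to the finite measure spaces
$\Sigma/G$ and $G\backslash\Sigma$, where they are equivariant for conjugation. By
\eqref{eq:selfmaps}, both are the identity. So $\Psi_2$ is a solution of
\eqref{eq:biequiv} with values in $\Sym(\cV)$, and condition (b) holds.

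Let $(X,c)$ be a coupling of $\Gamma$ with $G$. Proposition~\ref{prop-glue} gives
$f:X\to\Sym(\cV)$ and an action $\rho$ of $\Gamma$ on $\cV$ such that
$f(\gamma x)c(\gamma,x)=\rho(\gamma)f(x)$. For $w\in\cV$, let
\[
  \Omega_w:=\{\,(x,g)\in X\times G: f(x)gv=w\,\}.
\]
These sets partition $\Omega$, and $\gamma\Omega_w=\Omega_{\rho(\gamma)w}$. Fix $w$ with
$\Omega_w$ not null, and let $\Lambda$ be its stabilizer in $\Gamma$. The set
$X_w=\{x:f(x)^{-1}w\in Gv\}$ is $\Lambda$-invariant. For $x\in X_w$, choose $g_x$
measurably with $g_xv=f(x)^{-1}w$.

The map $(x,h)\mapsto(x,g_xh)$ identifies $X_w\times G_v$ with $\Omega_w$. Here $G_v$ is
open in $G$, and so is unimodular. Under this identification, $\Lambda$ acts by the cocycle
$g_{\lambda x}^{-1}c(\lambda,x)g_x\in G_v$. If $\gamma$ runs over representatives of
$\Gamma/\Lambda$, then $\bigcup_\gamma\gamma^{-1}(D\cap\Omega_{\rho(\gamma)w})$ is a
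fundamental domain for $\Lambda$ in $\Omega_w$. Its measure is at most that of $D$. Thus
$\Lambda$ is measure equivalent to $G_v$.
\end{proof}

\section{Proof of Proposition~\ref{prop-dichotomy}}\label{sec:proof-dichotomy}

We begin by removing the infinite center.

\begin{lemma}\label{lem-center}
Let $Z$ be an ergodic p.m.p.\ $\tS_0$-space. Let $\bM$ be a connected adjoint $\R$-simple
group such that $M=\bM(\R)$ is not compact, and let $\beta:\tS_0\times Z\to M$ have
algebraic hull $\bM$. Then $\beta$ is cohomologous to the pull-back of a cocycle over an
ergodic p.m.p.\ action of $\Symp_4(\R)$.
\end{lemma}

\begin{proof}
Let $C$ be the kernel of $\tS_0\to\Symp_4(\R)$. Let $Y$ be the disjoint union of the
projective spaces of the real rational representations of $\bM$, one from each of the
countably many isomorphism classes. Let $\cE$ be the set of $\beta|_C$-equivariant maps
$Z\to Y$.

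Since $C$ is amenable, the algebraic hull of $\beta|_C$ over each ergodic component of $C$
is amenable \cite[Theorem~9.2.3]{Zim}, and hence is a proper subgroup. By Chevalley's
theorem and Lemma~\ref{lem-components}, some member of $\cE$ takes values in the points
that are not fixed by $M$.

Choose a sequence $(\phi_j)$ that is dense in $\cE$ for convergence in measure. Let $N(z)$
be the intersection of the stabilizers of the points $\phi_j(z)$. It is an algebraic
subgroup, and for each $\phi\in\cE$ it fixes $\phi(z)$ almost everywhere. In particular it
is proper. As $C$ is central, $z\mapsto\beta(h,z)^{-1}\phi(hz)$ belongs to $\cE$ whenever
$\phi$ does. Therefore
\[
  N(hz)=\beta(h,z)N(z)\beta(h,z)^{-1}\qquad(h\in\tS_0).
\]
Because the hull is $\bM$, a $\beta$-equivariant map into an $M$-space with locally closed
orbits and algebraic stabilizers takes values in the fixed points
\cite[Lemma~5.2.11]{Zim}. Applied to a Grassmannian, this shows that the Lie algebra of
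$N(z)$ is a proper ideal. So $N(z)$ is finite. Applied to the finite subsets of $M$, it
shows that $N(z)$ is normal. So $N(z)$ is trivial.

By the descending chain condition, there is a least $r=r(z)$ such that the point
$(\phi_1(z),\dots,\phi_r(z))$ has trivial stabilizer. The function $r$ is $C$-invariant.
The orbits in $Y^r$ are locally closed, so the free part of $Y^r$ has an equivariant Borel
map to $M$. Composing gives a $\beta|_C$-equivariant map $Z\to M$. We can therefore assume
that $\beta(c,\cdot)=e$ for $c\in C$. Then
\[
  \beta(h,cz)=\beta(hc,z)=\beta(ch,z)=\beta(h,z),
\]
and $\beta$ descends to the action of $\tS_0/C$ on the space of ergodic components of $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-dichotomy}]
By Lemma~\ref{lem-center}, the conclusion of Theorem~\ref{thm-known}(c) holds for both of
our groups $H$. Let $\bL\subset\bM$ be the algebraic hull of $\beta$, and assume that
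$\beta$ takes values in $\bL(k)$. If $\bL=\bM$, we are done, since a surjection onto $\bM$
from its simply connected cover induces an automorphism of $\bM$.

Suppose that $\bL\ne\bM$. Over a finite ergodic extension $Z'$ of $Z$, the hull becomes the
identity component $\bL^0$ \cite[Proposition~9.2.6]{Zim}. Let $\bL'=\prod_i\bL_i$ be the
adjoint semisimple quotient of $\bL^0$, written as a product of $k$-simple groups. The image
of $\bL^0(k)$ in $\bL'(k)$ is open and of finite index, so the projection of the cocycle to
$\bL_i(k)$ has hull $\bL_i$. Since $\dim\bL_i<\dim\bM$, the simply connected cover of $\bM$
does not map onto $\bL_i$. Hence each projection is compact.

Thus there is an equivariant map from $Z'$ to $\bL'(k)/K$ for a compact subgroup $K$. On that
space $\bL^0(k)$ has finitely many orbits and amenable stabilizers. By
Theorem~\ref{thm-known}(a), $\beta$ is compact over $Z'$. So $Z$ has a $\beta$-equivariant map
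to the nonempty compact subsets of $\bM(k)$, obtained by taking the union of the compact cosets
over each finite fiber. The orbits in the space of compact subsets are closed and the
stabilizers are compact. By \cite[Lemma~5.2.11]{Zim}, $\beta$ is compact over $Z$.
\end{proof}

\section{Proof of Proposition~\ref{prop-affine}}\label{sec:proof-affine}

In this section $k=\Q_p$ and $H=\SL_n(k)$, so that $A=H\ltimes V$. Since $n\ge3$, the group
$H$ is transitive on linearly independent pairs of vectors, and the stabilizer of such a pair
is not compact. The same is true for covectors. The following lemma needs no integrability
assumption.

\begin{lemma}\label{lem-affine}
Let $Z$ be an ergodic p.m.p.\ $H$-space, and let $\alpha:H\times Z\to A$ be a cocycle such
that the linear part of $\alpha(s,z)$ is $s$. Then there is an $\alpha$-equivariant map
$f:Z\to V$.
\end{lemma}

\begin{proof}
Write $\alpha(s,z)v=sv+b(s,z)$. Let $H$ act on $Z\times V$ by $s(z,v)=(sz,\alpha(s,z)v)$, and
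hence on functions on $Z\times V$. For a nonzero $\ell\in V^*$, let $\cF_\ell$ be the set of
functions of the form $\ell(v)-u(z)$, with $u:Z\to k$ measurable and taken modulo null sets.
Then $s\cF_\ell=\cF_{s\ell}$.

Let $H_\ell\cong\SL_{n-1}(k)\ltimes k^{n-1}$ be the stabilizer of $\ell$, and let $U_\ell$ be
its unipotent radical. Let $P_\ell$ be the stabilizer of the line $k\ell$. It normalizes
$U_\ell$, and it acts on $k\ell$ by a surjective character $\lambda:P_\ell\to k^\times$ with
kernel $H_\ell$.

We claim that $\cF_\ell$ contains a $U_\ell$-invariant function. Equivalently, the cocycle
$\ell\circ b:H_\ell\times Z\to k$ is a coboundary on $U_\ell$. Let $\Xi$ be the group of
characters $\chi$ of $k$ for which $\chi\circ\ell\circ b$ is a coboundary on $U_\ell$. Thus
$\chi\in\Xi$ if and only if some function $\chi(\ell(v))\xi(z)$ with $|\xi|=1$ is
$U_\ell$-invariant. Applying $P_\ell$ to such functions shows that $\Xi$ is invariant under
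dilation by $k^\times$.

Now twist the representation of $H_\ell$ on $L^2(Z)$ by $\chi\circ\ell\circ b$. As $\chi$ tends
to the trivial character, the constant function becomes almost invariant. By relative
property~(T), there is a nonzero $U_\ell$-invariant vector for all $\chi$ near the trivial
character. Its modulus is constant because $U_\ell$ is ergodic. So $\Xi$ is open and invariant
under dilation, and it must contain every character. The claim follows from
Theorem~\ref{thm-known}(b).

Two $U_\ell$-invariant members of $\cF_\ell$ differ by a constant, so these functions form an
affine line over $k$. The group $P_\ell$ acts affinely on this line by
$F\mapsto\lambda(s)^{-1}sF$, with linear part $\lambda(s)^{-1}$. The perfect group $H_\ell$ acts
trivially, since the affine group of a line is solvable. The quotient $k^\times$ is abelian and
does not act by translations, so it has a unique fixed point $F_\ell$. By uniqueness,
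\[
  sF_\ell=F_{s\ell}\quad\text{and}\quad F_{t\ell}=tF_\ell
  \qquad(s\in H,\ t\in k^\times).
\]

If $\ell$ and $\ell'$ are independent, then $F_{\ell+\ell'}-F_\ell-F_{\ell'}$ is a function of $z$
alone. It is invariant under the noncompact group $H_\ell\cap H_{\ell'}$, and so is constant. By
transitivity the constant is the same for all independent pairs. It is also homogeneous of degree
one in $(\ell,\ell')$, so it is zero. Thus $F_\ell$ depends linearly on $\ell$, and
$F_\ell(z,v)=\ell(v-f(z))$ for some $f:Z\to V$. The identity $sF_\ell=F_{s\ell}$ says that $f$ is
equivariant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-affine}]
The group $A\subset\GL_{n+1}(k)$ is generated by unipotent one-parameter subgroups, and its
centralizer in $\Aff(V)$ is trivial. So condition (a) follows from Lemma~\ref{lem-unipotent}.

For condition (b), Lemmas \ref{lem-escape} and~\ref{lem-components} allow us to assume that $A$ is
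ergodic on $Z$ and that $\alpha$ escapes along both $H$ and $V$. Each $v\in V$ has $H$-conjugates
tending to zero, so $H$ is ergodic by Mautner's lemma. We straighten $\alpha$ first on $H$ and then
on $V$. The second step follows an idea of Witte \cite{Wit}.

Let $\beta:H\times Z\to\PGL_n(k)$ be the projectivized linear part of $\alpha|_H$. For a compact
subgroup $K$, the action of $A$ on $\PGL_n(k)/K$ has finitely many orbits and amenable stabilizers.
So if $\beta$ were compact, then $\alpha|_H$ would be compact by Theorem~\ref{thm-known}(a), and it
is not. By Proposition~\ref{prop-dichotomy}, there is $\psi:Z\to\GL_n(k)$ such that the linear part
of $\alpha^\psi(s,z)$ is $\epsilon(s,z)\vartheta(s)$. Here $\epsilon$ is a scalar cocycle, and
$\vartheta$ is either the identity or the inverse transpose.

Taking determinants gives $\epsilon(s,z)^n=\det\psi(sz)/\det\psi(z)$. Hence the class of $\det\psi$
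in the finite group $k^\times/(k^\times)^n$ is constant. After multiplying $\psi$ by a scalar
function, we can assume that $\det\psi$ is constant. We replace $\alpha$ by $\alpha^\psi$. This still
takes values in $A$, and $\epsilon$ now takes values in the group $\mu_n$ of $n$th roots of unity
in~$k$.

Over the finite extension $Z\times_\epsilon\mu_n$, the cocycle $\epsilon$ is a coboundary. Apply
Lemma~\ref{lem-affine} to each ergodic component of the extension, composing the action with
$\vartheta$ if necessary. We obtain an $\alpha|_H$-equivariant map from the extension to $V$. Averaging
over the fibers gives such a map on $Z$. Conjugating by the corresponding translations, we can assume
that
\[
  \alpha(s,z)=\epsilon(s,z)\vartheta(s)\qquad(s\in H).
\]

Now let $v\ne0$. Write $\tau_v$ for translation by $v$, and $H_v$ for the stabilizer of $v$ in $H$. The
relation $\tau_{sv}s=s\tau_v$ gives
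\begin{equation}\label{eq:conj}
  \alpha(\tau_{sv},sz)=\epsilon(s,\tau_vz)\,\vartheta(s)\,\alpha(\tau_v,z)\,
  \vartheta(s)^{-1}\epsilon(s,z)^{-1}.
\end{equation}
Average the distribution of $\alpha(\tau_v,\cdot)$ over left and right multiplication by $\mu_n$. By
\eqref{eq:conj}, the result is invariant under conjugation by $\vartheta(H_v)$. So $\alpha(\tau_v,z)$
commutes with $\vartheta(H_v)$ by Lemma~\ref{lem-unipotent}.

The only linear maps commuting with $\vartheta(H_v)$ are scalars. The vectors fixed by $\vartheta(H_v)$
form the line $kv$ if $\vartheta$ is the identity, and are zero otherwise. In the latter case $\alpha|_V$
would take values in $\mu_n$, which is impossible as $\alpha|_V$ is not compact. So $\vartheta$ is the
identity, and
\[
  \alpha(\tau_v,z)=a(v,z)\,\tau_{\phi_v(z)v}
  \qquad\text{with $a(v,z)\in\mu_n$ and $\phi_v(z)\in k$.}
\]
Substituting in \eqref{eq:conj} yields
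\begin{equation}\label{eq:phi}
  \phi_{sv}(sz)=\epsilon(s,z)\phi_v(z).
\end{equation}

The zero set of $\phi_v$ is $H_v$-invariant, so it is null or conull. By \eqref{eq:phi}, the same
alternative holds for every $v\neq0$. It must be null, again because $\alpha|_V$ is not compact. For
independent $v$ and $w$, the quotient $\phi_v/\phi_w$ is invariant under $H_v\cap H_w$, and so is constant.
By \eqref{eq:phi} this constant $r$ does not depend on the pair. Considering three independent vectors gives
$r^2=r$. Thus all the $\phi_v$ are equal to a single nonvanishing function $\phi$.

Replace $\alpha$ by $\alpha^{1/\phi}$. Then $\alpha(s,z)=s$ for $s\in H$, and
$\alpha(\tau_v,z)=a'(v,z)\tau_v$ for scalars $a'(v,z)$. For independent $v$ and $w$, the cocycle identity
says that
\[
  a'(v+w,z)(x+v+w)=a'(v,\tau_wz)\bigl(a'(w,z)(x+w)+v\bigr)\qquad(x\in V).
\]
Comparing the coefficients of $x$ and of $v$ gives $a'(w,z)=1$. Hence $\alpha(g,z)=g$ for all $g\in A$.
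\end{proof}

\section{Proof of Proposition~\ref{prop-central}}\label{sec:proof-central}

An automorphism of $S$ that commutes with all inner automorphisms is trivial. So condition (a) follows from
Lemma~\ref{lem-unipotent}, applied in the adjoint representation. The same argument applies to
$S_0\subset\Aut S_0$.

Write $q=(q_1,q_2)$, and let $H_i\subset G_\theta$ be the image of the $i$th factor of $\tS$. The groups
$H_i$ and $\ker q_i$ commute, and together they generate $G_\theta$. To prove condition (b), we can assume as
before that $G_\theta$ is ergodic on $Z$ and that $\alpha$ escapes along $H_1$ and $H_2$. Put
$\beta_j=q_j\circ\alpha$, viewed as a cocycle with values in $\Aut S_0$.

Let $Z_{ij}$ be the union of the ergodic components of $H_i$ over which $\beta_j|_{H_i}$ is cohomologous to
$q_i$. By Lemma~\ref{lem-components}, this set is measurable and there is $\psi_{ij}:Z_{ij}\to\Aut S_0$ with
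\begin{equation}\label{eq:psi}
  \psi_{ij}(hz)\beta_j(h,z)=q_i(h)\psi_{ij}(z)\qquad(h\in H_i).
\end{equation}
If $\psi'$ is another solution on an $H_i$-invariant set, then that set is essentially contained in $Z_{ij}$.
Moreover the distribution of $\psi'\psi_{ij}^{-1}$ is invariant under conjugation by $S_0$, so
$\psi'=\psi_{ij}$ there.

For $g\in\ker q_i$, the map $z\mapsto\psi_{ij}(gz)\beta_j(g,z)$ solves \eqref{eq:psi} on $g^{-1}Z_{ij}$,
because $g$ commutes with $H_i$. Therefore $Z_{ij}$ is invariant under $G_\theta$, and \eqref{eq:psi} holds for
all $h\in G_\theta$. So either $Z_{ij}$ is null, or $\beta_j$ is cohomologous to $q_i$ on all of $G_\theta$.

Suppose that $Z_{i1}$ and $Z_{i2}$ were both null. All $\R$-automorphisms of $\PGSp_4$ are inner. So by
Proposition~\ref{prop-dichotomy}, both $\beta_1|_{H_i}$ and $\beta_2|_{H_i}$ would be compact over almost every
ergodic component of $H_i$. For a compact subgroup $K$, the action of $G_\theta$ on $(\Aut S_0)^2/K$ has finitely
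many orbits and amenable stabilizers. By Theorem~\ref{thm-known}(a), applied to $\tS_0$, the cocycle
$\alpha|_{H_i}$ would be compact over almost every such component. This is impossible, since $\alpha$ escapes
along $H_i$.

Thus for each $i$ there is $j(i)$ such that $\beta_{j(i)}$ is cohomologous to $q_i$. The homomorphisms $q_1$ and
$q_2$ are not cohomologous, since on $H_2$ the first is trivial and the second is not compact. Hence
$j(1)\ne j(2)$. It follows that $q\circ\alpha$ is cohomologous in $(\Aut S_0)^2$ to $(q_1,q_2)$ or to
$(q_2,q_1)$, and these are conjugate in $\Aut S$. This proves Proposition~\ref{prop-central}, and with it
Theorem~\ref{thm-main}. \qed

\end{document}
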